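\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Kab}{K_S^{\mathrm{ab}}}
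\newcommand{\Kac}{K_S^{\mathrm{ac}}}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Lg}{Lg}
\numberwithin{equation}{section}

\begin{document}

\title[Hilbert's tenth problem in ray class towers]{Hilbert's tenth problem in ray class towers of imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert's tenth problem, ray class fields, anticyclotomic towers, rank stability}
\subjclass[2020]{11U05, 11R23, 11G40}

\begin{abstract}
Let $K$ be an imaginary quadratic field and let $L$ be an abelian extension of $K$, possibly infinite, in which only finitely many primes ramify. We prove that $\Z$ is diophantine in the ring of integers of $L$. A single polynomial with integer coefficients defines $\Z$ in this ring and in all of its subrings, so Hilbert's tenth problem is unsolvable over each of them. The result applies to the $\Z_p^2$-extension of $K$ for every prime $p$, and to the union of the ray class fields of conductors $m,m^2,m^3,\dots$ for every integer $m\geq1$. The proof combines the nonvanishing of two families of central $L$-values with a rigidity property of units in abelian extensions of $K$.
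\end{abstract}

\maketitle

\section{Introduction}

Hilbert's tenth problem for a ring $R$ asks for an algorithm that decides whether a polynomial equation with integer coefficients has a solution in $R$. For $R=\Z$ no such algorithm exists, by the work of Davis, Putnam, Robinson and Matiyasevich \cite{DPR,Mat}. The same is then true of any ring of characteristic zero in which $\Z$ is a diophantine subset. Denef and Lipshitz \cite{DL} conjectured that rings of integers of number fields have this property.

Ray and Weston \cite{RW} studied the conjecture in the anticyclotomic $\Z_p$-extension of an imaginary quadratic field $K$. They proved it for all finite layers when $p$ is odd and split in $K$ and there is a pair of $p$-congruent elliptic curves satisfying a list of arithmetic conditions. They verified these conditions for $K=\Q(\sqrt{-5})$ and $p=3$. Layers of other $\Z_p$-extensions were treated by M\"uller and Ray \cite{MuR} and by Lim \cite{Lim}. The conjecture itself has been settled by Koymans and Pagano \cite{KP} and by Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS}.

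\begin{theorem}[\cite{KP,ABHS}]\label{thm:KP}
For every number field $F$, the set $\Z$ is diophantine in $\cO_F$.
\end{theorem}

The defining equations depend on $F$, so this theorem gives no information about the union of a tower. Infinite extensions can behave differently: over the ring of all algebraic integers the problem is decidable \cite{Rum}. The following criterion is due to Mazur, Rubin and Shlapentokh \cite[Theorem 1.1]{MRS}.

\begin{theorem}[\cite{MRS}]\label{thm:MRS}
Let $L$ be an algebraic extension of a number field $F$, and suppose that $L$ is totally real or a quadratic extension of a totally real field. If there is an abelian variety $A_{/F}$ with $A(F)$ infinite and $A(L)/A(F)$ torsion, then $\cO_F$ is diophantine in $\cO_L$.
\end{theorem}

With theorems of Kato, Ribet and Rohrlich, it shows that $\Z$ is diophantine in $\cO_L$ whenever $L$ is an abelian extension of $\Q$ with finitely many ramified primes \cite[\S1]{MRS}. For arbitrary abelian extensions of $\Q$, the first-order theory of $\cO_L$ is undecidable \cite{MRS2}, which is a weaker conclusion. The hypothesis on real places in Theorem \ref{thm:MRS} excludes every field that contains an anticyclotomic $\Z_p$-extension.

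\subsection{Main results}
We prove the analogue, over imaginary quadratic fields, of the result on finitely ramified abelian extensions of $\Q$. For a finite set $S$ of prime numbers, let $\Kab$ be the maximal abelian extension of $K$ unramified outside $S$.

\begin{theorem}\label{thm:main}
Let $K$ be any imaginary quadratic field and $S$ any finite set of primes. There is a polynomial $\Phi\in\Z[x,y_1,\dots,y_r]$ such that, for every subring $R$ of the ring of integers of $\Kab$,
\[
\Z=\{x\in R\mid \Phi(x,y)=0\text{ for some }y\in R^r\}.
\]
In particular, if $L/K$ is an abelian extension with finitely many ramified primes, then $\Z$ is diophantine in $\cO_L$, and Hilbert's tenth problem for $\cO_L$ is unsolvable.
\end{theorem}

The group $\Gal(\Kab/K)$ has an open subgroup isomorphic to $\prod_{p\in S}\Z_p^2$. The case $S=\{p\}$ already contains the main theorem of \cite{RW} with all of its hypotheses removed. It also covers the $\Z_p^2$-extension, which is proposed there for further study.

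\begin{corollary}
Let $p$ be any prime and let $L$ be any subfield of the $\Z_p^2$-extension of $K$, of finite or infinite degree. Then $\Z$ is diophantine in $\cO_L$, by a polynomial that depends only on $K$ and $p$.
\end{corollary}

The arithmetic input is the following statement on Mordell--Weil groups. Let $\Kac\subset\Kab$ be the union of the ring class fields of $K$ whose conductors are supported on $S$.

\begin{theorem}\label{thm:MW}
Let $K$ and $S$ be as above.
\begin{enumerate}
\item There is an abelian variety $A_{/\Q}$ such that $A(\Q)$ is infinite and $A(\Kab)/A(\Kac)$ is a torsion group.
\item There is an elliptic curve $E_{/\Q}$ such that $E(\Q)$ is infinite and $E(\Kac)$ is finitely generated.
\end{enumerate}
\end{theorem}

\subsection{Method of proof}
The usual passage from rank stability to a diophantine definition makes an element $x$ congruent to a rational integer modulo a large ideal, and then bounds the conjugates of $x$. Such bounds are obtained from a bound on the degree or from real places, and we have neither. We use rank stability only to force the \emph{ideals} $(f(x))$ to be Galois invariant, for $f$ in a fixed finite set of polynomials. The quotients $\tau f(x)/f(x)$ are then units. Since $K$ has one infinite place, each character occurs at most once in the units of an abelian extension of $K$. An expansion at an inert prime shows that these quotients would violate this bound if $x$ did not lie in the expected subfield (Proposition \ref{prop:rigid}). The argument is in the spirit of Skolem's $p$-adic method. Congruences between units are also the basis of the first-order definitions in \cite{MRS3}.

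We do not construct one abelian variety of finite positive rank over $\Kab$. Instead we descend in two stages, using the two parts of Theorem \ref{thm:MW}. Both parts are proved by averaging central $L$-values over Galois conjugates, following Rohrlich \cite{Ro1,Ro2}. For part (1) we need Hecke characters that are not self-dual. For part (2) we need a version of the nonvanishing theorems of Vatsal and Cornut--Vatsal \cite{Va,CV} in which the conductor may grow at several primes at once. We prove both in the form required. For one prime, related averages are studied by Van Order \cite{VO}. The error term in part (2) is bounded by a sieve. This idea is due to Holowinsky \cite{Ho}, and for values of quadratic forms it appears in \cite{Te,BBK}.

\subsection{Outlook}
One would like to allow every abelian extension of $K$, and other base fields. We do not prove either extension. The criterion of section \ref{s5} permits infinitely many ramified primes, but the estimates of sections \ref{s3} and \ref{s4} need the order of a character to be comparable to the least rational integer in its conductor. That fails when $S$ is infinite. Over base fields of higher degree, the Galois orbits are too short for these estimates even when $S$ is finite.

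\subsection{Organization}
Section \ref{s2} fixes notation and records the results that we quote. The two parts of Theorem \ref{thm:MW} are proved in sections \ref{s3} and \ref{s4}. In section \ref{s5} we prove a general criterion, deduce Theorem \ref{thm:main}, and give an example.

\section{Preliminaries}\label{s2}

\subsection{Characters and Mordell--Weil groups}
We regard $K$ as a subfield of $\C$. Let $\cO$ be its ring of integers, $D$ its discriminant and $\varepsilon$ its quadratic character. Theorems \ref{thm:main} and \ref{thm:MW} for a set $S$ imply the same theorems for its subsets, so we assume that $S$ contains the primes dividing $6D$. Put
\[
\Z_S=\prod_{p\in S}\Z_p,\qquad \cO_S=\cO\otimes\Z_S,\qquad M_0=\prod_{p\in S}p^2 .
\]
If $\cR$ is an open subring of $\cO_S$ and $k\geq1$, the map $\Lg=M_0^{-1}\log$ is an isomorphism from $1+kM_0\cR$ onto $k\cR$, and
\begin{equation}\label{eq:log}
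\Lg(1+kM_0z)\equiv kz \pmod{k^2\cR}\qquad(z\in\cR).
\end{equation}
In particular, a character of $\cO_S^\times$ of order $k$ is trivial on $1+kM_0\cO_S$. Implied constants may always depend on $K$ and $S$. Hecke characters are taken to be primitive, and sums over ideals run over integral ideals prime to the conductor.

A Hecke character of finite order is a \emph{ring class character} if it is trivial on ideals generated by rational numbers. Its conductor then has the form $c\cO$, and it factors through $\Pic(\cO_c)$, where $\cO_c=\Z+c\cO$. The corresponding ring class field is denoted $K[c]$.

\begin{lemma}\label{lem:ring}
For each $M\geq1$ there is a constant $B$ with the following property. Let $\chi$ be a ring class character whose conductor $c>1$ is supported on $S$. Then the kernel of $\chi^M$ in $\Pic(\cO_c)$ has order at most $B$, and every integral ideal $\fa\neq\bar\fa$ prime to $c$ with $\chi(\fa)^M=1$ satisfies $\N\fa\geq(c/2)^{2/B}$.
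\end{lemma}

\begin{proof}
The order of $\chi$ is at least $c/M_0$, while $\#\Pic(\cO_c)\ll c$. This gives the first claim. It follows that $\fa^b=(\alpha)$ with $b\leq B$ and $\alpha\in\cO_c$. As $\fa\neq\bar\fa$, we have $\alpha\notin\Z$, and so $|\alpha|\geq c/2$.
\end{proof}

\begin{lemma}\label{lem:fg}
Let $A_{/\Q}$ be an abelian variety and $K\subseteq H\subseteq\Kac$. If $A(H)$ has finite rank, it is finitely generated.
\end{lemma}

\begin{proof}
An inert prime $q\notin S$ splits completely in $H/K$. Thus $A(H)$ embeds in $A(K_q)$ and has finite torsion subgroup, of order $e$ say. Choose a finite extension $F/K$ in $H$ with $A(H)/A(F)$ torsion. Then $\sigma Q-Q$ is torsion for $Q\in A(H)$ and $\sigma\in\Gal(H/F)$, so $eA(H)\subseteq A(F)$.
\end{proof}

Let $\Psi_S$ be the set of Hecke characters $\varphi$ of $K$, with conductor $\ff$ supported on $S$, such that
\[
\varphi((\alpha))=\alpha\,\nu(\alpha)
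\]
for a character $\nu$ of $(\cO/\ff)^\times$. Let $\kappa$ be the Dirichlet character obtained by restricting $\nu$ to $\Z$. It is odd. We call $\varphi$ \emph{self-dual} if $\kappa=\varepsilon$ on $\Z_S^\times$. Self-dual characters of conductor dividing $D$ exist. Indeed $\cO^\times$ embeds in $(\cO/D)^\times$ and meets $(\Z/D)^\times$ in $\{\pm1\}$, so we may choose $\nu$ to extend both $\varepsilon$ and $u\mapsto u^{-1}$.

The series $f_\varphi=\sum_\fa\varphi(\fa)q^{\N\fa}$ is a newform of weight $2$, level $|D|\N\ff$ and character $\varepsilon\kappa$ \cite[\S4.8]{Mi}. Let $A_\varphi$ be the associated $\Q$-simple abelian variety. Each Galois conjugate of $f_\varphi$ equals $f_{\varphi'}$ for some $\varphi'\in\Psi_S$, which we call a \emph{conjugate} of $\varphi$. It has conductor $\ff$ or $\bar\ff$, and it is self-dual if $\varphi$ is. We use the following theorems.

\begin{theorem}\label{thm:quoted}
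\begin{enumerate}
\item \textup{(Shimura \cite[Theorem 1]{Sh})} If $f$ is a newform of weight $2$ and $L(f,1)=0$, then $L(f^\sigma,1)=0$ for every automorphism $\sigma$ of $\C$.
\item \textup{(Kato \cite[Corollary 14.3]{Ka})} If $f$ is a newform of weight $2$ and $L(f,1)\neq0$, then the abelian variety attached to $f$ has finitely many rational points.
\item \textup{(Bertolini--Darmon--Rotger \cite{BDR})} Let $E_{/\Q}$ be an elliptic curve and $\varrho$ an odd irreducible two-dimensional Artin representation of $\Gal(H/\Q)$, with coprime conductors. If $L(E,\varrho,1)\neq0$, then $(E(H)\otimes\varrho)^{\Gal(H/\Q)}=0$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:jump}
Let $K\subseteq F_0\subseteq F$ be number fields that are abelian over $K$ and Galois over $\Q$. Suppose that $\rank A_\varphi(F)>\rank A_\varphi(F_0)$. Then there are a conjugate $\varphi'$ of $\varphi$ and a character $\chi$ of $\Gal(F/K)$, nontrivial on $\Gal(F/F_0)$, such that $A_{\varphi'\chi}(\Q)$ is infinite and $L(\varphi'\chi,1)=0$.
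\end{lemma}

\begin{proof}
The quotient $\Res_{F/\Q}A_\varphi/\Res_{F_0/\Q}A_\varphi$ has a $\Q$-simple factor of positive rank. The Galois representation of $f_{\varphi'}$ is induced from $\varphi'$, so the Tate module of this quotient is a sum of the representations attached to forms $f_{\varphi'\chi}$ as in the statement. By Faltings' isogeny theorem the simple factor is isogenous to one of the $A_{\varphi'\chi}$. Now apply Theorem \ref{thm:quoted}(2).
\end{proof}

\subsection{Diophantine definitions}\label{ss:dioph}
A subset of a ring $R$ is \emph{diophantine} if it is the projection to one coordinate of the zero set of finitely many polynomials over $R$. We need to keep track of the field in which the auxiliary variables can be found.

Fix a number field $F$ and an algebraic extension $L/F$ such that $\sqrt\ell\notin L$ for some prime $\ell$. By a \emph{formula} we mean an expression built from polynomial equations and inequations over $F$ and conditions ``$x$ is integral'', using conjunction, disjunction and existential quantifiers. It can be interpreted in $F$ or in $L$.

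\begin{definition}
For $X\subseteq F^k$ and $Y\subseteq L^k$, write $X\prec Y$ if there is a formula that holds in $F$ at every point of $X$, and holds in $L$ only at points of $Y$. We use the same notation for subsets of projective varieties, by means of homogeneous coordinates.
\end{definition}

For integral values of the free variables, a formula is equivalent to the solvability in integral elements of one polynomial equation over $\cO_F$, and the same polynomial serves for $F$ and for $L$. This is standard \cite[\S4]{MRS}. One writes field elements as fractions and replaces $a\neq0$ by the solvability of $(2u-1)(3v-1)=aw$. Disjunctions become products, and $f=g=0$ becomes $f^2-\ell g^2=0$.

\section{Hecke $L$-values and CM abelian varieties}\label{s3}

The first part of Theorem \ref{thm:MW} will be deduced from the following statement.

\begin{proposition}\label{prop:hecke}
We have $L(\varphi,1)\neq0$ for all but finitely many of the characters $\varphi\in\Psi_S$ that are not self-dual.
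\end{proposition}

Fix $\psi\in\Psi_S$, and let $K(\psi)$ be the number field generated over $K$ by its values. Let $M$ be a positive integer divisible by $M_0\prod_{p\in S}(p^2-1)$, by the class number of $K$, and by the order of the character $\nu$ attached to $\psi$. Assume also that $K(\psi)\cap\Q^{\mathrm{ab}}\subseteq\Q(\mu_M)$. Any multiple of $M$ has the same properties. In this section, implied constants may depend on $M$.

Let $\varphi\in\Psi_S$, with $\ff,\nu,\kappa$ as above. The character $\theta=(\varphi/\psi)^M$ has finite order, say $n$, and $\theta((\alpha))=\nu(\alpha)^M$. Hence $\nu^{Mn}=1$ and
\begin{equation}\label{eq:cond}
\N\ff\ll n^2 .
\end{equation}
For $t\in\Z$ put $a=1+Mt$. There is an automorphism $\sigma_a$ of $\C$ that fixes $K(\psi)$ and acts on $\mu_{M^\infty}$ by $\zeta\mapsto\zeta^a$. The values of $\varphi/\psi$ lie in $\mu_{M^\infty}$, so $\sigma_a$ carries $\varphi$ to $\varphi\theta^t$. Thus all the characters $\varphi\theta^t$ are conjugates of $\varphi$ of conductor $\ff$.

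The kernel of $\kappa$ on $1+M_0\Z_S$ is $1+P\Z_S$, for a positive multiple $P$ of $M_0$ supported on $S$. Note that $\kappa^M$ takes each value $O(1)$ times on $(\Z/P)^\times$.

\subsection{Ideals with a given character value}
A \emph{line} is a class of fractional ideals modulo multiplication by $\Q^\times$.

\begin{lemma}\label{lem:count}
Let $R\geq1$ and $\zeta\in\C$. The number of lines that contain an integral ideal $\fa$ prime to $S$, with $\theta(\fa)=\zeta$ and $\N\fa\leq R^2$, is
\[
\ll R^{5/6}+R(R/n)^{1/11}+R^2/n .
\]
\end{lemma}

\begin{proof}
Multiply by fixed integral representatives of the ray classes modulo $M_0$. It then suffices to count, up to rational multiples, the elements $\alpha\in1+M_0\cO$ with $|\alpha|\ll R$ and a prescribed value of $\nu(\alpha)^M$. Call these the solutions, and fix one of them, $\alpha_0$.

The order $n'$ of $\nu^M$ on $1+M_0\cO_S$ is supported on $S$. It satisfies $n'\asymp n$, because $\theta^{n'}$ is a ray class character modulo $M_0$. On this group we can write
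\[
\nu(\alpha)^M=\exp\bigl(2\pi i\,\xi(\Lg\alpha)/n'\bigr)
\]
with $\xi:\cO_S\to\Z_S$ linear and surjective. Put $n_1=\gcd(n',\xi(1))$ and $m=n'/n_1$. Comparing indices, we see that $\xi^{-1}(n_1\Z_S)$ is the ring $\cR=\Z_S+n_1\cO_S$. The form $\eta=\xi/n_1$ maps $\cR$ to $\Z_S$, and $\eta(1)$ is a unit modulo $m$. Every solution is of the form
\[
\alpha=\alpha_0\gamma,\qquad \gamma\in\cU:=1+M_0\cR,\qquad \eta(\Lg\gamma)\equiv0\pmod m .
\]
In particular the solutions lie in the lattice $\Lambda=\cO\cap\alpha_0\cR$, which has index $n_1$ in $\cO$. Counting its primitive vectors, we find that the number of solutions up to rational multiples is
\begin{equation}\label{eq:count1}
\ll 1+R^2/n_1\ll 1+R^2m/n .
\end{equation}

For a second bound, let $q\geq1$ satisfy $q^2\mid m$. Sort the solutions by the class of $\gamma$ in $\cU/\cU^q$, a group of order $q^2$. At most $q$ classes occur. By \eqref{eq:log}, any solution in the class of a solution $\alpha$ equals $\alpha+qM_0\beta$, with $\beta$ in
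\[
\Lambda_\alpha=\{\beta\in\Lambda\mid \eta(\beta/\alpha)\equiv0 \bmod q\}.
\]
This lattice has index $q$ in $\Lambda$ and depends only on the class. If $\beta_\alpha$ is a shortest nonzero vector in it, the class contains
\[
\ll 1+\frac{R}{q|\beta_\alpha|}+\frac{R^2}{n_1q^3}
\]
solutions.

We claim that a given nonzero $\beta\in\Lambda$ lies in $\Lambda_\alpha$ for at most $M_0|\beta|^2$ classes of solutions. Put $\delta=\beta/\alpha_0\in\cR$ and $\gamma^{-1}=1+M_0z$. The condition is
\[
\eta(\delta)+M_0\eta(\delta z)\equiv0\pmod q .
\]
At $z=\bar\delta$ the linear part equals $M_0|\beta|^2$ times a unit modulo $q$. So at most $qM_0|\beta|^2$ elements of $\cU/\cU^q$ satisfy the condition. They form a union of cosets of the image of $1+M_0\Z_S$. Each coset has $q$ elements, and $\eta(\Lg\gamma)\equiv0\pmod q$ for exactly one of them. This proves the claim.

It follows that $|\beta_\alpha|\leq q^{1/5}$ for only $O(q^{4/5})$ classes, so the sum of $1/|\beta_\alpha|$ over all classes is $O(q^{4/5})$. The number of solutions is therefore $\ll q+Rq^{-1/5}+R^2/(n_1q^2)$. As $m$ is supported on $S$, we may take $q\asymp\min(m^{1/2},R^{5/6})$, and the bound becomes
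\[
\ll R^{5/6}+Rm^{-1/10}+R^2/n .
\]
Combine this with \eqref{eq:count1}, using $\min(Rm^{-1/10},R^2m/n)\leq R(R/n)^{1/11}$.
\end{proof}

\begin{lemma}\label{lem:tail}
For $T>0$, $0<X\leq n^2$ and $\zeta\in\C$,
\[
\sum_{\N\fa>T,\ \theta(\fa)=\zeta}\frac{\varphi(\fa)}{\N\fa}\,e^{-\N\fa/X}\ll T^{-1/12}+(X/n^2)^{1/22}.
\]
\end{lemma}

\begin{proof}
First restrict the sum to ideals prime to $S$. Those on a given line are the multiples $r\fa_0$ of a single ideal, with $r\geq1$ prime to $S$. We have $\varphi((r))=r\kappa(r)$, and the condition on $\theta$ prescribes $\kappa(r)^M$. Consider the function on $\Z$ that equals $\kappa(r)$ when $r$ is prime to $S$ and $\kappa(r)^M$ has the prescribed value, and is zero otherwise. It is odd, has period $P$, and is supported on $O(1)$ classes modulo $P$. Hence its partial sums are $O(1)$. By partial summation the line contributes $O(\N\fa_1^{-1/2}e^{-\N\fa_1/X})$, where $\fa_1$ is the first of its ideals to occur in the sum. By Lemma \ref{lem:count} the total is
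\[
\ll\sum_{R}\bigl(R^{-1/6}+(R/n)^{1/11}+R/n\bigr)e^{-R^2/X},
\]
where $R=2^j\max(1,\sqrt T)$ with $j\geq0$. This is within the stated bound.

In general, write $\fa=\fs\fa'$ with $\fs$ supported on $S$ and $\fa'$ prime to $S$. Apply the case just proved with $T/\N\fs$ and $X/\N\fs$, and note that $\sum_\fs\N\fs^{-1/2+1/12}$ converges.
\end{proof}

\subsection{Root numbers}
Let $W(\varphi)$ be the root number of $\varphi$. For a root of unity $\zeta$, let $w_\varphi(\zeta)$ be the mean value of the periodic function $t\mapsto W(\varphi\theta^t)\zeta^{-t}$.

\begin{lemma}\label{lem:root}
We have $w_\varphi(\zeta)\ll P^{-1/2}$. If $P\mid M$, then $w_\varphi(\zeta)=W(\varphi)$ for one value of $\zeta$, and $w_\varphi(\zeta)=0$ for all others.
\end{lemma}

\begin{proof}
Choose an integral ideal $\fc$ prime to $S$ with $\fc\ff\sqrt D=(b)$. By Hecke's formula \cite[\S3.3]{Mi},
\[
W(\varphi)=C\varphi(\fc)^{-1}G(\nu),\qquad G(\nu)=\sum_{x\in\fc/\fc\ff}\nu(x)e^{2\pi i\operatorname{Tr}(x/b)},
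\]
where $C$ depends only on $\ff$, $\fc$ and $b$. Up to a root of unity, $G(\nu)$ is a product of local Gauss sums. Those of conductor exponent one lie in $\Q(\mu_M)$. Each of the others is a power of $\sqrt p$ times a root of unity, by the theorem of Lamprecht and Dwork \cite[\S1]{Ta}, and $\sqrt p\in\Q(\mu_M)$ for $p\in S$. So $G(\nu)=\zeta_1g$ with $g\in\Q(\mu_M)$ and $\zeta_1\in\mu_{M^\infty}$. Substituting $x\mapsto ax$ gives
\[
G(\nu^a)=\kappa(a)^a\sigma_a(G(\nu))=\kappa(a)^a\zeta_1^{Mt}G(\nu).
\]
Consequently there is a root of unity $\zeta_0$ such that
\[
W(\varphi\theta^t)=W(\varphi)\,\zeta_0^t\,\kappa(a)^a\qquad(a=1+Mt).
\]
If $P\mid M$ then $\kappa(a)=1$, which gives the second claim.

For the first, choose a positive multiple $h$ of $M$ with $P\mid h^2$ and $h\ll\sqrt P$. The map $x\mapsto\kappa(1+hx)$ is a character of $\Z/h$. Writing $a+h=a(1+h/a)$ in $\Z_S$, we obtain
\[
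\kappa(a+h)^h=\kappa(a)^h,\qquad \kappa(a+h)^{a+h}=\kappa(a)^a\,\kappa(a)^h\,\kappa(1+h).
\]
So on each class of $t$ modulo $h/M$, the function being averaged is a geometric progression with ratio $(\zeta_0/\zeta)^{h/M}\kappa(1+h)\kappa(a)^h$. Its mean is zero unless this ratio is $1$. The character $\kappa^h$ has order at least $P/(Mh)$ on $1+M\Z_S$, so the ratio is $1$ for a proportion $O(P^{-1/2})$ of the classes.
\end{proof}

\subsection{Nonvanishing and rank stability}

\begin{proof}[Proof of Proposition \ref{prop:hecke}]
Suppose that $\varphi_1,\varphi_2,\dots$ are distinct, are not self-dual, and satisfy $L(\varphi_i,1)=0$. Then $\N\ff_i\to\infty$. After passing to a subsequence, the group $I$ of fractional ideals prime to $\ff_i$ is independent of $i$, and one of the following holds.
\begin{enumerate}
\item[(a)] $P_i\to\infty$.
\item[(b)] $\kappa_i=\kappa$ is independent of $i$.
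\end{enumerate}
In case (b) we enlarge $M$ so that $P\mid M$ and $\kappa^M=1$, and then double it. Each $\theta_i$ is then the square of a ring class character of conductor dividing $\ff_i$. In both cases $n_i\to\infty$, by \eqref{eq:cond}.

By a diagonal argument we may assume that, for every $\fa\in I$, the limits
\[
\varphi_\infty(\fa)=\lim_i\varphi_i(\fa),\qquad w(\fa)=\lim_i w_{\varphi_i}(\theta_i(\fa))
\]
exist, and that $\theta_i(\fa)$ is either eventually equal to $1$ or eventually different from $1$. The ideals for which it is eventually $1$ form a subgroup $\cK$ of $I$.

Whenever $X,Y>0$ and $XY=|D|\N\ff/4\pi^2$, the functional equation gives
\[
L(\varphi,1)=\sum_\fa\frac{\varphi(\fa)}{\N\fa}e^{-\N\fa/X}+W(\varphi)\sum_\fa\frac{\overline{\varphi(\fa)}}{\N\fa}e^{-\N\fa/Y}.
\]
Apply this to $\varphi_i\theta_i^t$, whose central value vanishes by Theorem \ref{thm:quoted}(1). Multiply by $\theta_i(\fb)^{-t}$ for a fixed $\fb\in I$, and average over $t$. Fix $T$ and a large $Y$, and let $i\to\infty$. Then $X\to\infty$ and $X\ll n_i^2/Y$, so Lemma \ref{lem:tail} yields
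\[
\sum_{\fa\in\fb\cK,\ \N\fa\leq T}\frac{\varphi_\infty(\fa)}{\N\fa}+\sum_\fa w(\fa\fb)\frac{\overline{\varphi_\infty(\fa)}}{\N\fa}e^{-\N\fa/Y}\ll T^{-1/12}+Y^{-1/22}.
\]
The parameters $T$ and $Y$ are independent. Hence the first sum has a limit $\Sigma(\fb)$ as $T\to\infty$, the second has a limit $\Sigma^*(\fb)$ as $Y\to\infty$, and
\begin{equation}\label{eq:limit}
\Sigma(\fb)+\Sigma^*(\fb)=0\qquad(\fb\in I).
\end{equation}

\emph{Case} (a). Here $w=0$ by Lemma \ref{lem:root}, so $\Sigma$ vanishes identically. If $r>0$ is rational and prime to $S$, and $(r)\in\cK$, then a fixed positive power of $r$ is congruent to $1$ modulo $P_i$ for all large $i$. Thus $r=1$. Letting $i\to\infty$ in Lemma \ref{lem:count}, we see that each coset of $\cK$ contains $O(R^{5/6})$ integral ideals prime to $S$ of norm at most $R^2$, uniformly in the coset. Separating the part of $\fa$ supported on $S$ as before, we conclude that the series $\Sigma(\fb)$ converge absolutely. Let $\mathfrak P$ be the product of the prime ideals in $I$ of norm at most $z$. By M\"obius inversion,
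\[
0=\sum_{\fd\mid\mathfrak P}\mu(\fd)\frac{\varphi_\infty(\fd)}{\N\fd}\Sigma(\fd^{-1})=\sum_{\fa\in\cK,\ (\fa,\mathfrak P)=1}\frac{\varphi_\infty(\fa)}{\N\fa}.
\]
The right side tends to $1$ as $z\to\infty$, a contradiction.

\emph{Case} (b). Every $\fa\in I$ with $\fa=\bar\fa$ has rational square, so it lies in $\cK$. Conversely, let $\fa\in\cK$, and multiply it by the norm of its denominator. The conductor of $\theta_i$ tends to infinity, so Lemma \ref{lem:ring} shows that $\fa=\bar\fa$. Therefore
\[
\Sigma(\cO)=L(\kappa,1)\prod_{\mathfrak p\mid D,\ \mathfrak p\in I}\Bigl(1+\frac{\varphi_\infty(\mathfrak p)}{\N\mathfrak p}\Bigr)\neq0,
\]
where $\kappa$ is extended by zero to the integers not prime to $\ff_i$. By \eqref{eq:limit}, $w$ is not identically zero. By Lemma \ref{lem:root} it is a constant multiple of the indicator function of a coset $\fc\cK$.

Let $q=\fq\bar\fq$ be a split prime that is prime to $S$ and to $\fc$. The integral ideals in $\fq\cK$ are $\fq$ times those in $\cK$. The integral ideals in $\fq^{-1}\fc\cK$ are $\bar\fq$ times those in $\fc\cK$. Hence
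\[
\Sigma(\fq)=q^{-1}\varphi_\infty(\fq)\,\Sigma(\cO),\qquad \Sigma^*(\fq)=q^{-1}\overline{\varphi_\infty(\bar\fq)}\,\Sigma^*(\cO).
\]
Now \eqref{eq:limit} gives $\varphi_\infty(\fq)=\overline{\varphi_\infty(\bar\fq)}$, and so $q\kappa(q)=|\varphi_\infty(\bar\fq)|^2=q$. Thus $\kappa$ is trivial on almost all split primes, which forces it to be $1$ or $\varepsilon$. Since $\kappa$ is odd, the $\varphi_i$ are self-dual, a contradiction.
\end{proof}

We now avoid the finitely many exceptions by imposing deep ramification at an auxiliary prime.

\begin{proof}[Proof of Theorem \ref{thm:MW}(1)]
Let $\varphi_0\in\Psi_S$ be self-dual, let $N_0$ be the level of $f_{\varphi_0}$, and fix a prime $r\notin S$. By the theory of complex multiplication, the cyclic isogeny $\C/\cO_{N_0r^k}\to\C/\cO_{r^k}$ is a point of $X_0(N_0)$ defined over $K[N_0r^k]$, and its degree tends to infinity with $k$. There is a nonconstant map $X_0(N_0)\to A_{\varphi_0}$ over $\Q$, and the images of these points also have unbounded degree. So the group $\bigcup_kA_{\varphi_0}(K[N_0r^k])$ is not finitely generated. By Lemma \ref{lem:fg}, applied to $S\cup\{r\}$, it has infinite rank.

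The rank therefore increases from $K[N_0r^{k-1}]$ to $K[N_0r^k]$ for infinitely many $k$. For such a $k$, Lemma \ref{lem:jump} provides a self-dual $\varphi\in\Psi_{S\cup\{r\}}$, of conductor divisible by $r^k$, with $A_\varphi(\Q)$ infinite. Take $k$ so large that $r^k$ divides the conductor of none of the exceptions to Proposition \ref{prop:hecke} for the set $S\cup\{r\}$. Put $A=A_\varphi$.

Let $F\subset\Kab$ be a finite extension of $K$ that is Galois over $\Q$, and let $F_0=F\cap\Kac$. A character $\chi$ of $\Gal(F/K)$ that is nontrivial on $\Gal(F/F_0)$ is not a ring class character, and it is unramified at $r$. So for every conjugate $\varphi'$ of $\varphi$, the character $\varphi'\chi$ is not self-dual and has conductor divisible by $r^k$. Hence $L(\varphi'\chi,1)\neq0$. Lemma \ref{lem:jump} gives $\rank A(F)=\rank A(F_0)$, and the result follows.
\end{proof}

\section{Elliptic curves in ring class towers}\label{s4}

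\begin{theorem}\label{thm:ring}
Let $E_{/\Q}$ be a semistable elliptic curve whose conductor $N$ is prime to $S$ and satisfies $\varepsilon(N)=-1$. Then $E(\Kac)$ is finitely generated.
\end{theorem}

In this section implied constants may depend on $E$, and $d(\cdot)$ is the divisor function. Put $\lambda_p=a_p(E)/\sqrt p$. Let $g$ be the multiplicative function with $g(p)=|\lambda_p|$ and $g(p^k)=(k+1)^2$ for $k\geq2$.

\subsection{A sieve estimate}
Since $E$ is semistable, it has no complex multiplication. Its symmetric square and fourth power are therefore cuspidal \cite{GJ,Kim,KS}. In the unitary normalization, their $L$-functions and the twists by $\varepsilon$ are holomorphic and nonzero at $1$. Consequently, if $u_p$ and $v_p$ are their coefficients at $p$, the sums over $p\leq H$ of $(1+\varepsilon(p))u_p/p$ and $(1+\varepsilon(p))v_p/p$ are bounded. For $p\nmid N$ we have $u_p=\lambda_p^2-1$ and $u_p^2=1+u_p+v_p$. As in \cite{EMS}, the bound $|\lambda_p|\leq2$ gives $|\lambda_p|-1\leq u_p/2-u_p^2/18$. Thus
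\begin{equation}\label{eq:ST}
\sum_{p\leq H}\frac{(1+\varepsilon(p))(g(p)-1)}{p}\leq-\frac1{18}\log\log H+O(1).
\end{equation}

We use the following special case of Henriot's uniform Nair--Tenenbaum bound \cite[Corollary 2 and the preceding remark]{He}.

\begin{theorem}[Henriot]\label{thm:henriot}
There are absolute constants $C$ and $C'$ with the following property. Let $G$ be a multiplicative function with $0\leq G\leq d^2$. Let $f\in\Z[x]$ be a primitive irreducible quadratic polynomial, with leading coefficient $a$, discriminant $\Delta$, and $\rho(p)$ roots modulo $p$. Let $\|f\|$ be the sum of the absolute values of its coefficients. If $H\geq C'\|f\|^{1/7}$, then
\[
\sum_{H<x\leq2H}G(|f(x)|)\leq CH\prod_{p\mid a\Delta}\Bigl(1+\frac1p\Bigr)^C\exp\Bigl(\sum_{p\leq H}\frac{\rho(p)(G(p)-1)}p\Bigr).
\]
\end{theorem}

\begin{lemma}\label{lem:sieve}
Let $Q=ax^2+bxy+a'y^2$ be a reduced primitive positive definite form of discriminant $Dc^2$, with $c$ sufficiently large. For $X\geq1$ and $\epsilon>0$,
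\[
\sum_{y\neq0,\ Q(x,y)\leq X}g(Q(x,y))\ll_\epsilon X^{1+\epsilon}/c .
\]
If $X\geq c^{3/2}$, the sum is $\ll (X/c)(\log X)^{-1/20}$.
\end{lemma}

\begin{proof}
We have $a\ll c$, $aa'\asymp c^2$ and $Q\geq(ax^2+a'y^2)/2$. So in the sum $|x|\ll\sqrt{X/a}$ and $|y|\ll\sqrt{aX}/c$, and the sum is empty unless $X\geq a/2$. It has $O(X/c)$ terms, which gives the first bound.

Let $X\geq c^{3/2}$, and choose an integer $H\asymp\sqrt{X/a}$ exceeding all the $|x|$ that occur. Then $H\gg X^{1/6}$. Fix $y$, and let $e$ be the content of $Q(x,y)$ as a polynomial in $x$. As $Q$ is primitive, $e$ divides $a$ and $y^2$, so it divides $\gcd(a,y)^2$. Let $G$ be the multiplicative function that agrees with $d^2$ on powers of primes dividing $a$, and with $g$ on other prime powers. Then
\[
g(em)\leq d(e)^2G(m)\leq d(\gcd(a,y))^4G(m).
\]
Apply Theorem \ref{thm:henriot} to $f(x)=Q(x-4H,y)/e$ on the interval $(3H,6H]$. This is permitted since $\|f\|\ll X$. For $p\nmid2aDcy$ we have $\rho(p)=1+\varepsilon(p)$ and $G(p)=g(p)$. The remaining primes contribute a factor $(\log\log X)^{O(1)}$. By \eqref{eq:ST},
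\[
\sum_{|x|<H}g(Q(x,y))\ll d(\gcd(a,y))^4H(\log X)^{-1/19}.
\]
Finally, sum over $y$, using
\[
\sum_{1\leq y\leq Y}d(\gcd(a,y))^4\leq Y\sum_{k\mid a}\frac{d(k)^4}{k}\ll Y(\log\log X)^{O(1)}.\qedhere
\]
\end{proof}

\subsection{The Galois average}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
Let $\chi$ be a ring class character of large conductor $c$ supported on $S$, and write
\[
L(E/K,\chi,s+\tfrac12)=\sum_\fa\lambda(\fa)\chi(\fa)\N\fa^{-s}.
\]
The coefficients $\lambda(\fa)$ do not depend on $\chi$, and $|\lambda(\fa)|\leq g(\N\fa)$. Put $N_1=N|D|/4\pi^2$. The function $(N_1c^2)^s\Gamma(s)^2L(E/K,\chi,s)$ is entire. Its sign under $s\mapsto2-s$ is $\varepsilon(-N)=+1$; see \cite[\S1]{CV}. Hence
\[
L(E/K,\chi,1)=2\sum_\fa\frac{\lambda(\fa)\chi(\fa)}{\sqrt{\N\fa}}V\Bigl(\frac{\N\fa}{c^2}\Bigr),\qquad V(y)=\frac1{2\pi i}\int_{(2)}\Gamma(1+s)^2\Bigl(\frac{N_1}y\Bigr)^s\frac{ds}s,
\]
and $V(y)\ll(1+y)^{-2}$. Fix $M$ as in section \ref{s3}. The characters $\chi^{1+Mt}$ are Galois conjugates of $\chi$. The mean of their central values is given by the same sum, restricted to the ideals with $\chi(\fa)^M=1$.

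This condition holds whenever $\fa=\bar\fa$. To evaluate the contribution of these ideals, put
\[
Z(s)=\sum_{\fa=\bar\fa}\lambda(\fa)\chi(\fa)\N\fa^{-1/2-s},\qquad w=1+2s .
\]
For $p\nmid NDc$, the Euler factor of $Z$ is $(1+\varepsilon(p)p^{-w})L_p(\Sym^2E,w)$. This is also the Euler factor of $L(\Sym^2E,w)L(\varepsilon,w)/\zeta(2w)$. The factor is $1$ for $p\mid c$, it is $(1-p^{-1-w})^{-1}$ for $p\mid N$, and it is $(1\pm\lambda_pp^{-w/2}+p^{-w})^{-1}$ for the remaining primes $p\mid D$. So there are finitely many possibilities for $Z$. Each is holomorphic and of polynomial growth for $\operatorname{Re}s\geq-1/8$, and satisfies $Z(0)\neq0$. Moving the contour, we see that these ideals contribute $2Z(0)+O(c^{-1/4})$, with $|Z(0)|\gg1$.

By Lemma \ref{lem:ring}, the other ideals lie in at most $B$ classes of $\Pic(\cO_c)$. Let $Q$ be the reduced form attached to one of these classes. The integral ideals prime to $c$ in the class correspond to the vectors $\pm(x,y)$ with $Q(x,y)$ prime to $c$, and $\N\fa=Q(x,y)$. The vectors with $y=0$ give the rational multiples of one ideal $\fa_0$. They remain to be counted only if $\fa_0\neq\bar\fa_0$. In that case $\N\fa_0\geq(c/2)^{2/B}$, and they contribute $O(c^{-1/(2B)})$. For the vectors with $y\neq0$, apply Lemma \ref{lem:sieve} with $X$ running over powers of $2$. Their contribution is
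\[
\ll\sum_{X<c^{3/2}}\frac{X^{1/2+\epsilon}}c+(\log c)^{-1/20}\sum_{X\geq c^{3/2}}\frac{X^{1/2}}{c}\Bigl(1+\frac X{c^2}\Bigr)^{-2}\ll(\log c)^{-1/20}.
\]

Thus, once $c$ is large, some Galois conjugate $\chi'$ of $\chi$ has $L(E/K,\chi',1)\neq0$. Also $\chi'^2\neq1$, so the representation of $\Gal(K[c]/\Q)$ induced by $\chi'$ is irreducible. It is odd, and its conductor $|D|c^2$ is prime to $N$. By Theorem \ref{thm:quoted}(3), $\chi'$ does not occur in $E(K[c])\otimes\C$. This representation is defined over $\Q$, so $\chi$ does not occur in it either. Hence $E(\Kac)$ has finite rank, and Lemma \ref{lem:fg} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MW}(2)]
For $a\in\Z$, consider
\[
E_a:\ y^2+y=x^3-ax,\qquad \Delta=64a^3-27=(4a-3)(16a^2+12a+9).
\]
Fix a class of $a$ modulo $|D|M_0$ with $a\equiv1\pmod3$ and $a\equiv0\pmod p$ for the other $p\in S$. Then $\Delta$ is prime to $S$, and $\varepsilon(\Delta)$ is constant on the class. On this class $\Delta$ has no fixed prime divisor, and its irreducible factors are distinct and have degree at most $2$. By the elementary squarefree sieve, $\Delta$ is squarefree for infinitely many $a$ of each sign. For these values $E_a$ is semistable of conductor $|\Delta|$. As $\varepsilon$ is odd, one choice of sign gives $\varepsilon(|\Delta|)=-1$, and Theorem \ref{thm:ring} applies.

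The triple of the point $(0,0)$ has $x$-coordinate $(1-2a^3)/a^4$. For $|a|\geq2$ this does not lie in $\frac14\Z$, so $(0,0)$ has infinite order by the Nagell--Lutz theorem.
\end{proof}

\section{A general criterion}\label{s5}

\begin{theorem}\label{thm:criterion}
Let $K\subseteq L_0\subseteq L$ be fields, with $L$ abelian over $K$ and Galois over $\Q$. Assume the following.
\begin{enumerate}
\item Infinitely many primes are inert in $K$, are unramified in $L$, and divide the degree of no finite subextension of $L/K$.
\item There is an abelian variety $A_{/\Q}$ with $A(\Q)$ infinite and $A(L)/A(L_0)$ torsion.
\item There is an elliptic curve $E_{/\Q}$ with $E(\Q)$ infinite and $E(L_0)$ finitely generated.
\end{enumerate}
Then a single polynomial with integer coefficients gives a diophantine definition of $\Z$ in every subring of $\cO_L$.
\end{theorem}

We keep these hypotheses until the theorem is proved. Fix a finite extension $F$ of $K$ in $L_0$ with $E(L_0)=E(F)$. The relation $\prec$ will refer to $F$ and $L$. Embed $A$ in a projective space over $\Q$, with origin $(1:0:\dots:0)$, and fix an integral Weierstrass model of $E$. Choose an odd prime $\ell$ as in (1), so large that these models of $A$ and $E$ extend to abelian schemes over $\Z_{(\ell)}$. For a number field $F'$, write $\cO_{F',\ell}=\cO_{F'}\otimes\Z_\ell$.

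\subsection{Rigidity of units}

\begin{proposition}\label{prop:rigid}
There is a finite set $\cP$ of polynomials $f\in\cO_F[X]$ with $f(0)\equiv1\pmod\ell$ that has the following property. Let $F'$ be a finite extension of $F$ in $L$, let $\tau\in\Gal(F'/F)$, and let $z\in F'$ be of the form
\[
z=t+\ell^ky,\qquad t\in\ell\cO_{F,\ell},\quad k\geq1,\quad y\in\cO_{F',\ell}.
\]
If $\tau f(z)/f(z)\in\cO_{F'}^\times$ for all $f\in\cP$, then $\tau y\equiv y\pmod\ell$.
\end{proposition}

\begin{proof}
Let $\cG$ be the multiplicative group of elements with constant term $1$ in the ring $\cO_{F,\ell}[Z]/(Z^{\ell+1})$. It is a finitely generated $\Z_\ell$-module. So for some $e\geq1$, every element congruent to $1$ modulo $\ell^e$ lies in $\cG^\ell$. Let $\cP$ be a set of polynomials over $\cO_F$ of degree at most $\ell$ that represent, modulo $\ell^e$, all those with constant term congruent to $1$ modulo $\ell$.

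Given $g\in\cG$, regarded as a polynomial of degree at most $\ell$, choose $f\in\cP$ with $f(X)\equiv g(X-t)\pmod{\ell^e}$. Then $f(t+Z)/f(t)\equiv g(Z)\pmod{\ell^e}$. By Nakayama's lemma, the elements $f(t+Z)/f(t)$ generate a dense subgroup of $\cG$. Thus, for $b\in\cO$ and $j\in\{1,\ell\}$, there are integers $n_f$ with
\[
\prod_{f\in\cP}\Bigl(\frac{f(t+Z)}{f(t)}\Bigr)^{n_f}\equiv1+bZ^j\mod{(\ell^{kj+1},Z^{\ell+1})}
\]
in $\cO_{F,\ell}[[Z]]$. Substitute $Z=\ell^k\tau y$ and $Z=\ell^ky$, and divide. We obtain a global unit
\begin{equation}\label{eq:unit}
\prod_{f\in\cP}\Bigl(\frac{\tau f(z)}{f(z)}\Bigr)^{n_f}\equiv1+\ell^{kj}b\bigl((\tau y)^j-y^j\bigr)\pmod{\ell^{kj+1}}.
\end{equation}

Put $G=\Gal(F'/K)$ and $m=k\ell$. Let $U$ be the group of units of $\cO_{F'}$ congruent to $1$ modulo $\ell^m$, and let $V\subseteq\cO_{F'}/\ell$ be its image under the $G$-homomorphism $u\mapsto(u-1)/\ell^m$. Let $w$ be the class of $\tau y-y$ modulo $\ell$. Use \eqref{eq:unit}, raised to the power $\ell^{m-k}$ when $j=1$. It shows that
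\[
bw\in V\quad\text{and}\quad bw^\ell\in V\qquad\text{for all }b\in\cO .
\]

The group $G$ permutes the infinite places of $F'$ simply transitively. By Dirichlet's unit theorem, $U\otimes\Q$ embeds in $\Q[G]$. So the torsion-free module $U\otimes\Z_\ell$ is isomorphic to an ideal of $\Z_\ell[G]$. Since $G$ is abelian of order prime to $\ell$, this ring is a product of discrete valuation rings. Hence $V$ is a cyclic module over $\F_\ell[G]$, which is a product of fields. In such a module, every element killed by the annihilator of $w$ is a multiple of $w$.

Choose $b\in\cO$ whose class in $\cO/\ell=\F_{\ell^2}$ is not in $\F_\ell$. Multiplication by $b$ and the $\ell$-th power map are $\F_\ell[G]$-linear endomorphisms of $\cO_{F'}/\ell$. It follows that $bw=\alpha\cdot w$ and $w^\ell=\beta\cdot w$ for some $\alpha,\beta\in\F_\ell[G]$. Then
\[
b^\ell w^\ell=(\alpha\cdot w)^\ell=\alpha\cdot(w^\ell)=\alpha\beta\cdot w=\beta\cdot(bw)=bw^\ell .
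\]
As $b^\ell-b$ is a unit modulo $\ell$, we get $w^\ell=0$. The ring $\cO_{F'}/\ell$ is reduced, so $w=0$.
\end{proof}

\subsection{Invariant ideals}
For a field $F\subseteq L'\subseteq L$, put
\[
\cI(L')=\{x\in L^\times\mid \tau x/x\in\cO_L^\times\text{ for all }\tau\in\Gal(L/L')\}.
\]
The approximation step in the next proof is taken from Poonen \cite[\S4]{Po}.

\begin{lemma}\label{lem:ideals}
Let $B_{/\Q}$ be an abelian variety and $Q_0\in B(\Q)$ a point of infinite order. If $\Z Q_0\prec B(L')$, then $F^\times\prec\cI(L')$.
\end{lemma}

\begin{proof}
The ratios of coordinates of points of $\Z Q_0$ form an infinite set $T\subset\Q$ with $T\prec L'$. Let $t_1,\dots,t_g\in\Q(B)$ be local parameters at the origin, and put $h_s=\sum_is^it_i$. Let $W\subset\Q$ be the set of those quotients $h_s(Q')/h_s(Q)$, with $s\in T$ and $Q,Q'\in\Z Q_0$, that are defined. Then $W\prec L'$.

For every prime $p$, the $p$-adic logarithm $\log_pQ_0$ is a nonzero tangent vector. Given finitely many primes, we can therefore choose $s\in T$ with $dh_s(\log_pQ_0)\neq0$ for each of them. For $k\in\Z$, the quotient $h_s(k\,j!\,Q_0)/h_s(j!\,Q_0)$ then tends to $k$ at each of these primes as $j\to\infty$. Let $b_1,\dots,b_n$ be a $\Z$-basis of $\cO_F$, and put $W_F=\sum_iWb_i$. Then $W_F\prec L'$, and every element of $\cO_F$ can be approximated by elements of $W_F$ at any finite set of primes.

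Consider the following formula in a nonzero integral variable $x$. There exist nonzero $w_1,w_2$ satisfying the formula for $W_F\prec L'$, and integral elements $u_j,v_j,y_j,z_j$, such that
\[
(1+xu_j)w_j=xv_j,\qquad z_j=w_jy_j\qquad(j=1,2),\qquad x=z_1+z_2 .
\]
If it holds in $L$, then $v(x)=\min_j\max(v(w_j),0)$ for every nonarchimedean valuation $v$ of $L$. Since $w_j\in L'$, this gives $x\in\cI(L')$.

Conversely, let $x\in\cO_F$ be nonzero. Choose $w_1\in W_F$ with the same valuation as $x$ at the primes dividing $2x$. Choose $w_2\in W_F$ with the same valuation as $x$ at these primes and at those in the numerator of $w_1$. The denominator of $w_j/x$ is prime to $x$, which provides $u_j$ and $v_j$. The numerator ideals of $w_1$ and $w_2$ have sum $x\cO_F$, which provides $y_j$ and $z_j$. So $\cO_F\setminus\{0\}\prec\cI(L')$, and the lemma follows by taking quotients.
\end{proof}

\subsection{Proof of the main theorem}

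\begin{proof}[Proof of Theorem \ref{thm:criterion}]
\emph{Step 1: $F^\times\prec\cI(L_0)$.} Consider the condition that a point $Q$ of $A$ has coordinates $(1+\ell x_0:\ell x_1:\dots:\ell x_r)$ with all $x_i$ integral. It is satisfied by the multiples of some point of infinite order in $A(\Q)$. Suppose that $Q\in A(L)$ satisfies it, and let $\tau\in\Gal(L/L_0)$. Then $\tau Q-Q$ is a torsion point that reduces to the origin at the primes above $\ell$. It is zero, because $\ell$ is odd and unramified. So $Q\in A(L_0)$, and Lemma \ref{lem:ideals} applies.

\emph{Step 2: $F^\times\prec\cI(F)$.} Let $z=-x/y$ be the usual parameter of the formal group of $E$. Consider the condition that a point $Q$ of $E$ has coordinates $(\ell x_0:1+\ell x_1:\ell x_2)$ with all $x_i$ integral, and that $f(z(Q))$ satisfies the formula of Step 1 for every $f\in\cP$. These values are congruent to $1$ modulo $\ell$, hence nonzero. So the condition holds in $F$ for the multiples of some point of infinite order in $E(\Q)$. By Lemma \ref{lem:ideals}, it suffices to show that any $Q\in E(L)$ satisfying it lies in $E(F)$.

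Let $Q$ be defined over a finite extension $F'$ of $F$ in $L$, and put $H=\Gal(F'/F'\cap L_0)$. We work in the $\Z_\ell[H]$-module $\widehat E(\ell\cO_{F',\ell})$, and note that $\ell\nmid\#H$. The trace $\sum_{\tau\in H}\tau Q$ lies in $E(L_0)=E(F)$. So the average $Q_1=(\#H)^{-1}\sum_{\tau\in H}\tau Q$ has parameter $t\in\ell\cO_{F,\ell}$.

Suppose that $Q\neq Q_1$, and write $z(Q-Q_1)=\ell^ky'$ with $k\geq1$ and $y'\in\cO_{F',\ell}\setminus\ell\cO_{F',\ell}$. The point $Q-Q_1$ has trace zero, so $\sum_{\tau\in H}\tau y'\equiv0\pmod\ell$. By the formal group law, $z(Q)=t+\ell^ky$ with $y\equiv y'\pmod\ell$. Since $f(z(Q))\in\cI(L_0)$ for $f\in\cP$, Proposition \ref{prop:rigid} gives $\tau y'\equiv y'\pmod\ell$ for all $\tau\in H$. Hence $\#H\cdot y'\equiv0\pmod\ell$, a contradiction. So $Q$ is fixed by $H$, and $Q\in E(L_0)=E(F)$.

\emph{Step 3: $\cO_F\prec\cO_F$.} Consider the condition that $x$ is integral and that $f(\ell x)$ satisfies the formula of Step 2 for every $f\in\cP$. It holds in $F$ for all $x\in\cO_F$. Suppose that it holds in $L$ for some $x\notin F$. Put $F'=F(x)$, and let $t\in\ell\cO_{F,\ell}$ be the average of the conjugates of $\ell x$ over $F$. Then $\ell x=t+\ell^ky$ with $k\geq1$, where $y\in\cO_{F',\ell}$ has trace zero and is nonzero modulo $\ell$. This contradicts Proposition \ref{prop:rigid}, exactly as in Step 2.

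\emph{Step 4.} Take a diophantine definition of $\Z$ in $\cO_F$, which exists by Theorem \ref{thm:KP}, and impose the formula of Step 3 on all of its variables. This shows that $\Z\prec\Z$. By \S\ref{ss:dioph} there is a polynomial $\Phi_0(x,y_1,\dots,y_s)$ over $\cO_F$ with two properties: every zero over $\cO_L$ has $x\in\Z$, and every $x\in\Z$ extends to a zero over $\cO_F$. With $b_1,\dots,b_n$ a $\Z$-basis of $\cO_F$, put
\[
\Phi=\prod_{\sigma:F\hookrightarrow L}\Phi_0^\sigma\Bigl(x,\sum_i\sigma(b_i)y_{i1},\dots,\sum_i\sigma(b_i)y_{is}\Bigr).
\]
This polynomial has coefficients in $\Z$, and every $x\in\Z$ extends to a zero of it over $\Z$. At a zero over $\cO_L$, the factor belonging to some $\sigma$ vanishes. Extend $\sigma$ to an automorphism of $L$ and apply its inverse. We find that $\sigma^{-1}x\in\Z$, so $x\in\Z$. Therefore $\Phi$ defines $\Z$ in every ring between $\Z$ and $\cO_L$.
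\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:criterion} with $L=\Kab$ and $L_0=\Kac$. A prime dividing the degree of a finite subextension of $L/K$ divides the class number of $K$ or $\prod_{p\in S}p(p^2-1)$, so condition (1) holds. Conditions (2) and (3) are Theorem \ref{thm:MW}. Finally, an algorithm for deciding solvability over $R$ would, by means of $\Phi$, give one over $\Z$, and there is none \cite{DPR,Mat}.
\end{proof}

\subsection{An explicit example}
Take $K=\Q(\sqrt{-5})$, the field considered in \cite{RW}, and $S=\{2,3,5\}$. The curve $y^2+y=x^3-x$ has conductor $37$, the prime $37$ is inert in $K$, and the point $(0,0)$ has infinite order. By Theorem \ref{thm:ring} this curve has a finitely generated group of points over $\bigcup_kK[30^k]$, so it can serve as $E$ above. The resulting polynomial defines $\Z$ in the ring of integers of the compositum of all $\Z_2$-, $\Z_3$- and $\Z_5$-extensions of $K$. The same polynomial defines $\Z$ in the ring of integers of the anticyclotomic $\Z_3$-extension and of each of its layers.

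\begin{thebibliography}{ABHS25}

\bibitem[ABHS25]{ABHS} L. Alp\"oge, M. Bhargava, W. Ho and A. Shnidman. Rank stability in quadratic extensions and Hilbert's tenth problem for the ring of integers of a number field. arXiv:2501.18774.

\bibitem[BDR15]{BDR} M. Bertolini, H. Darmon and V. Rotger. Beilinson--Flach elements and Euler systems II: the Birch--Swinnerton-Dyer conjecture for Hasse--Weil--Artin $L$-series. \emph{J. Algebraic Geom.} 24 (2015), 569--604.

\bibitem[BBK22]{BBK} V. Blomer, F. Brumley and I. Khayutin. The mixing conjecture under GRH. arXiv:2212.06280.

\bibitem[CV07]{CV} C. Cornut and V. Vatsal. Nontriviality of Rankin--Selberg $L$-functions and CM points. In \emph{$L$-functions and Galois representations}, London Math. Soc. Lecture Note Ser. 320 (2007), 121--186.

\bibitem[DPR61]{DPR} M. Davis, H. Putnam and J. Robinson. The decision problem for exponential diophantine equations. \emph{Ann. of Math.} 74 (1961), 425--436.

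\bibitem[DL78]{DL} J. Denef and L. Lipshitz. Diophantine sets over some rings of algebraic integers. \emph{J. London Math. Soc.} (2) 18 (1978), 385--391.

\bibitem[EMS84]{EMS} P. D. T. A. Elliott, C. J. Moreno and F. Shahidi. On the absolute value of Ramanujan's $\tau$-function. \emph{Math. Ann.} 266 (1984), 507--511.

\bibitem[GJ78]{GJ} S. Gelbart and H. Jacquet. A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$. \emph{Ann. Sci. \'Ecole Norm. Sup.} 11 (1978), 471--542.

\bibitem[Hen12]{He} K. Henriot. Nair--Tenenbaum bounds uniform with respect to the discriminant. \emph{Math. Proc. Cambridge Philos. Soc.} 152 (2012), 405--424; erratum, 157 (2014), 375--377.

\bibitem[Hol09]{Ho} R. Holowinsky. A sieve method for shifted convolution sums. \emph{Duke Math. J.} 146 (2009), 401--448.

\bibitem[Kat04]{Ka} K. Kato. $p$-adic Hodge theory and values of zeta functions of modular forms. \emph{Ast\'erisque} 295 (2004), 117--290.

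\bibitem[Kim03]{Kim} H. Kim. Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$. \emph{J. Amer. Math. Soc.} 16 (2003), 139--183.

\bibitem[KS02]{KS} H. Kim and F. Shahidi. Cuspidality of symmetric powers with applications. \emph{Duke Math. J.} 112 (2002), 177--197.

\bibitem[KP24]{KP} P. Koymans and C. Pagano. Hilbert's tenth problem via additive combinatorics. arXiv:2412.01768.

\bibitem[Lim26]{Lim} M. F. Lim. On Iwasawa theory of abelian varieties over $\Z_p^2$-extension with applications to Diophantine stability and integrally Diophantine extensions. arXiv:2604.05739.

\bibitem[Mat70]{Mat} Yu. V. Matiyasevich. The Diophantineness of enumerable sets. \emph{Dokl. Akad. Nauk SSSR} 191 (1970), 279--282.

\bibitem[MRS24a]{MRS} B. Mazur, K. Rubin and A. Shlapentokh. Existential definability and diophantine stability. \emph{J. Number Theory} 254 (2024), 1--64.

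\bibitem[MRS24b]{MRS3} B. Mazur, K. Rubin and A. Shlapentokh. Defining $\Z$ using unit groups. \emph{Acta Arith.} (2024).

\bibitem[MRS26]{MRS2} B. Mazur, K. Rubin and A. Shlapentokh. The first-order theory of the ring of integers of any abelian extension of $\Q$ is undecidable. arXiv:2611.19103.

\bibitem[Miy89]{Mi} T. Miyake. \emph{Modular forms}. Springer, 1989.

\bibitem[MR24]{MuR} K. M\"uller and A. Ray. Hilbert's tenth problem for families of $\Z_p$-extensions of imaginary quadratic fields. arXiv:2406.01443.

\bibitem[Poo25]{Po} B. Poonen. Rank stability makes rings of integers diophantine. arXiv:2510.19553.

\bibitem[RW23]{RW} A. Ray and T. Weston. Hilbert's tenth problem in anticyclotomic towers of number fields. arXiv preprint, February 2023.

\bibitem[Roh84a]{Ro1} D. Rohrlich. On $L$-functions of elliptic curves and anticyclotomic towers. \emph{Invent. Math.} 75 (1984), 383--408.

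\bibitem[Roh84b]{Ro2} D. Rohrlich. On $L$-functions of elliptic curves and cyclotomic towers. \emph{Invent. Math.} 75 (1984), 409--423.

\bibitem[Rum86]{Rum} R. Rumely. Arithmetic over the ring of all algebraic integers. \emph{J. Reine Angew. Math.} 368 (1986), 127--133.

\bibitem[Shi77]{Sh} G. Shimura. On the periods of modular forms. \emph{Math. Ann.} 229 (1977), 211--221.

\bibitem[Tat77]{Ta} J. Tate. Local constants. In \emph{Algebraic number fields: $L$-functions and Galois properties}, Academic Press (1977), 89--131.

\bibitem[Tem11]{Te} N. Templier. A nonsplit sum of coefficients of modular forms. \emph{Duke Math. J.} 157 (2011), 109--165.

\bibitem[VO12]{VO} J. Van Order. Rankin--Selberg $L$-functions in cyclotomic towers, I and II. arXiv:1207.1672 and arXiv:1207.1673.

\bibitem[Vat02]{Va} V. Vatsal. Uniform distribution of Heegner points. \emph{Invent. Math.} 148 (2002), 1--46.

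\end{thebibliography}
\end{document}
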